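# The Poisson bracket conjecture fails in every dimension above two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Polterovich conjectured that pb(𝒰)·e(𝒰) is bounded below by a positive constant, over all covers 𝒰 of a given closed symplectic manifold by displaceable open sets. We disprove this conjecture, and its weak form, on every closed symplectic manifold of dimension at least four: both factors can be made arbitrarily small at once. We then prove that pb(𝒰)·e(𝒰) ≥ 1/(64m²) on every closed symplectic manifold, where m is the multiplicity of the cover. As a universal inequality, this is sharp up to the constant.

## 1. Introduction

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$. For a finite smooth partition of unity $f=(f_i)$ put
$$\nu(f)=\max_{|a_i|,|b_j|\le1}\Big\|\Big\{\sum a_if_i,\sum b_jf_j\Big\}\Big\|_\infty .$$
For a finite open cover $\mathcal U=\{U_1,\dots,U_N\}$, the invariant $pb(\mathcal U)$ is the infimum of $\nu(f)$ over partitions with $\operatorname{supp}f_i\subset U_i$.

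The displacement energy $e(X)$ is the infimum of the Hofer length $\int_0^1(\max G_t-\min G_t)\,dt$ over Hamiltonians $G$ with $\phi_G^1(X)\cap\overline X=\emptyset$. Put $e(\mathcal U)=\max_i e(U_i)$.

The first statement below was proposed by Polterovich [P] in his study of quantum noise. Both are formulated as conjectures in [Pay].

* **Poisson bracket conjecture.** There is $C(M,\omega)>0$ such that $pb(\mathcal U)\,e(\mathcal U)\ge C$ for all covers by displaceable sets.
* **Weak Poisson bracket conjecture.** There is $C(M,\omega)>0$ such that $pb(\mathcal U)\ge C$ for all such covers.

### Previous results

Buhovsky, Logunov and Tanny [BLT] proved both conjectures for surfaces. Payette [Pay] gave another proof in positive genus.

In higher dimensions, the method of Entov, Polterovich and Zapolsky [EPZ] gives a lower bound of order $N^{-2}$ for $pb\cdot e$; see [P]. Bounds of order $d^{-2}$, where
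$$d=\max_i\#\{j:\overline U_i\cap\overline U_j\ne\emptyset\}$$
is the *degree* of the cover or of an enlargement of it, are due to Polterovich [P], Seyfaddini [Se], Ishikawa [I], Tanny [T] and Buhovsky–Tanny [BT]. Each needs hypotheses on $M$ and on the shape or separation of the sets.

Dickstein [D] does not discuss the conjectures, but his obstruction to the thick-fiber property implicitly gives displaceable covers with small $pb$ on certain irrational manifolds. His displacing Hamiltonians have size of order $1/pb$, so these covers do not contradict the main conjecture.

### New results

**Theorem A.** Let $\dim M\ge4$. For every $\varepsilon>0$ there is a finite open cover $\mathcal U$ of $M$ with
$$pb(\mathcal U)<\varepsilon\qquad\text{and}\qquad e(\mathcal U)<\varepsilon .$$

Together with [BLT], this shows that each conjecture holds for $M$ if and only if $M$ is a surface.

The *multiplicity* $m$ of a cover is the largest number of its sets that contain a common point. We have $m\le d\le N$, and $d$ is not bounded in terms of $m$.

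**Theorem B.** On every closed symplectic manifold, every finite cover of multiplicity at most $m$ by displaceable open sets satisfies
$$pb(\mathcal U)\,e(\mathcal U)\ge\frac1{64\,m^2}.$$

**Theorem C.**

1. If $\dim M=2n\ge4$, then for all large $N$ there is a cover of $M$ by at most $N$ sets with $pb(\mathcal U)\le C_M$ and $e(\mathcal U)\le C_MN^{-2+2/n}$.
2. There is an absolute constant $C$ such that, for every $m\ge25$, some standard symplectic torus has a cover by displaceable sets of multiplicity at most $m$ with $pb(\mathcal U)\,e(\mathcal U)\le C/m^2$.

The optimal exponent in a fixed dimension $2n\ge4$ therefore lies between $2-2/n$ and $2$. We do not determine it. The sets in our counterexamples are not symplectic balls.

### Method

We adapt two ideas from [D]. The first is to divide a partition of unity into a few colours, each a disjoint union of pieces, so that all *partial sums* of colours have uniformly controlled differentials. We do this on the nerve of an arbitrary cover to prove Theorem B.

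The second is to displace the members of an almost commuting partition by a shear. We use sawtooth shears. These have small energy, but they work only after a set of codimension two has been removed. The main observation is that removing such a set costs arbitrarily little in $pb$. For other effects of removing small sets, see [Bi, HHO, OS].

Here is a sketch on $T^4=T^2_p\times T^2_q$. Fix a partition of unity $\chi_a(q)$ supported in squares of side $1/3$. Take $k^2$ evenly spaced translates of a fine lattice $\ell\mathbb Z^2\subset T^2_p$. Let $g_\beta(p)$ be a partition of unity in which $g_\beta$ vanishes near the $\beta$-th translate and is about $k^{-2}$ elsewhere. Then $\sum|dg_\beta|=O(1/(k\ell))$, so $\nu\big((\chi_ag_\beta)\big)\to0$ as $k\to\infty$. A sawtooth Hamiltonian $h_1(p_1)+h_2(p_2)$, of slope $1/2$ and size $O(\ell)$, moves one of $q_1,q_2$ by $1/2$ at each point of $\operatorname{supp}(\chi_ag_\beta)$. So each support has displacement energy $O(\ell)$.

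The proofs of Theorems A and C are elementary. Theorem B uses standard properties of spectral invariants, listed in §4.3.

## 2. Slowly varying partitions of unity

Our conventions are $\dot q=\partial_pH$, $\dot p=-\partial_qH$ and $\{F,H\}=dF(X_H)$.

Displacement energy is monotone under inclusion and invariant under Hamiltonian diffeomorphisms. A compact set with $e<\varepsilon$ has an open neighbourhood with $e<\varepsilon$. Hence a partition of unity $f$ with all $e(\operatorname{supp}f_i)<\varepsilon$ yields a cover with $e(\mathcal U)<\varepsilon$ and $pb(\mathcal U)\le\nu(f)$. If the neighbourhoods are small, the cover has the same multiplicity as the family of supports. So for Theorems A and C it suffices to construct partitions of unity.

Fix a Riemannian metric compatible with $\omega$, so that $|\{F,G\}|\le|dF||dG|$. For a finite family $g=(g_\beta)$ of functions put
$$V(g)=\sup\sum_\beta|dg_\beta| .$$
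Then $\nu(g)\le V(g)^2$. The product $(g_\beta g'_\gamma)$ of two partitions of unity has $V\le V(g)+V(g')$.

**Lemma 2.1.** Let $\chi=(\chi_a)$ be a partition of unity. For each $a$, let $g^a$ be a partition of unity on a neighbourhood of $\operatorname{supp}\chi_a$ with $V(g^a)\le\delta$. Then $f=(\chi_ag^a_\beta)$ satisfies
$$\nu(f)\le\nu(\chi)+2\delta V(\chi)+\delta^2 .$$

*Proof.* Let $F=\sum s_{a\beta}\chi_ag^a_\beta$ with $|s_{a\beta}|\le1$. At any given point,
$$dF=\sum_a c_a\,d\chi_a+\xi,\qquad |c_a|=\Big|\sum_\beta s_{a\beta}g^a_\beta\Big|\le1,\qquad|\xi|\le\sum_a\chi_a\sum_\beta|dg^a_\beta|\le\delta .$$
Expand the bracket of two such functions at that point. ∎

**Lemma 2.2.** Let $u_1,\dots,u_L$ be smooth functions with values in $[0,1]$, of which at most $L/2$ differ from $1$ at any point. Then $g_\beta=u_\beta/\sum_\gamma u_\gamma$ is a partition of unity with $V(g)\le4V(u)/L$.

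*Proof.* The sum $S=\sum u_\gamma$ is at least $L/2$, and $\sum|dg_\beta|\le2S^{-1}\sum|du_\beta|$. ∎

When estimating $V(u)$ we use the fact that $du_\beta=0$ wherever $u_\beta=1$.

## 3. Proof of Theorem A

Throughout this section $n\ge2$. Call a compact set $X\subset M$ **$\varepsilon$-soluble** if for every $\delta>0$ there is a partition of unity $g$ on $M$ with
$$V(g)\le\delta\qquad\text{and}\qquad e(X\cap\operatorname{supp}g_\beta)<\varepsilon\quad\text{for all }\beta .$$
Note that $X$ is fixed before $\delta$. We will find a Poisson commuting partition of unity with $\varepsilon$-soluble supports and then apply Lemma 2.1.

### 3.1. Opening a hole in a hypersurface

Let $H\in C^\infty(M)$, $c\in\mathbb R$, and $Y=\{H=c,\ dH\neq0\}$. Near each point of $Y$ there are Darboux coordinates $(p,q,z)$, with $z=(p_2,q_2,\dots,p_n,q_n)$, in which $p=H-c$. In such a chart $X_H=\partial_q$. A **box** is a set
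$$B=\{|p|\le a,\ |q|\le5a,\ |z|\le8b\}$$
inside such a chart, where $a,b>0$. Its **hole** is
$$O(B)=\{|p|<a,\ |q|<a,\ |z|<b\}.$$

**Lemma 3.1.** Let $B$ be a box and $0<\eta<a$. There is $s>0$ with the following property. For every $\delta>0$ there are a partition of unity $g$ on $M$ with $V(g)\le\delta$, and Hamiltonian diffeomorphisms $\psi_\beta$ supported in $B$, such that
$$\psi_\beta\big(B\cap\{|p|\le s\}\cap\operatorname{supp}g_\beta\big)\subset\big(B\cap\{|p|\le\eta\}\big)\setminus O(B).$$

*Proof.* **Constants.** Fix a smooth function $\mu:\mathbb R\to[0,1]$ supported in $(-2a,2a)$ and equal to $1$ on $[-a,a]$. Fix a smooth function $\lambda$ supported in $(-3a,3a)$ with $\lambda'=-1$ on $[-2a,2a]$. Put
$$h=\frac{\eta}{1+\max|\lambda'|}\le\frac\eta2,\qquad s=\frac h{16}.$$
Divide $(-2b,2b)$ into open intervals $I_1,\dots,I_J$ of equal length $\ell$, so small that
$$4b\ell\max|\mu'|\le h/4.\tag{1}$$
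None of these choices depends on $\delta$.

**The partition.** Put $I_0=(b^2,4b^2)$, $w_0=|z|^2$ and $w_1=\dots=w_J=p_2$. Extend $q$ and the $w_j$ from $B$ to smooth functions on $M$. Divide $(-a,a)$ and each $I_j$ into $k$ equal open intervals.

For $\beta=(i,i')\in\{1,\dots,k\}^2$, consider the rectangle formed by the $i$-th part of $(-a,a)$ and the $i'$-th part of $I_j$. Let $\varphi_{\beta j}:\mathbb R^2\to[0,1]$ be supported in this rectangle, equal to $1$ near its centre, and with gradient $O(k)$. Set
$$u_\beta=\prod_{j=0}^J\big(1-\varphi_{\beta j}(q,w_j)\big).$$
At any point and for each $j$, at most one $\beta$ has $\varphi_{\beta j}(q,w_j)\ne0$. So at most $J+1$ of the $u_\beta$ differ from $1$, and $V(u)=O(k)$. For large $k$, Lemma 2.2 gives a partition of unity with $V(g)=O(1/k)\le\delta$.

Fix $\beta$, and let $X=B\cap\{|p|\le s\}\cap\operatorname{supp}g_\beta$. The centres of the rectangles belonging to $\beta$ have the form $(t,t_j)$, with a common $t\in(-a,a)$ and with $t_j\in I_j$. Put $R=\sqrt{t_0}\in(b,2b)$ and
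$$\Gamma=\{|z|=R\}\cup\big\{|z|\le2b,\ p_2\in\{t_1,\dots,t_J\}\big\}\subset\mathbb R^{2n-2}.$$
The compact set $X$ misses $\{q=t,\ z\in\Gamma\}$. Hence, for some $0<r<\min(a,b)$, no point of $X$ satisfies both $|q-t|\le r$ and $\operatorname{dist}(z,\Gamma)\le r$.

We move $X$ in three steps. Its trajectories will stay in $\{|p|\le\eta\}$. We tacitly multiply each Hamiltonian by a function of $p$ that is supported in $(-a,a)$ and equals $1$ near $[-\eta,\eta]$. This makes all three Hamiltonians supported in $B$.

**Step 1: stretch the cuts into slits.** Choose a diffeomorphism $f$ of $\mathbb R$, supported in $(-5a,5a)$, with
$$f([t-r,t+r])=[-3a,3a],\qquad f'\ge1/4 .$$
This is possible because each complementary interval in $(-5a,5a)$ has length less than $6a$ and must be mapped onto an interval of length $2a$.

Let $v_\tau$ be the vector field generating $f_\tau=(1-\tau)\mathrm{id}+\tau f$. Let $\kappa(z)\in[0,1]$ be a radial function, equal to $1$ for $|z|\le3b$ and supported in $|z|<8b$. Apply the time-one map of the Hamiltonian
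$$\kappa(z)\,p\,v_{\tau\kappa(z)}(q),\qquad\tau\in[0,1].$$
Its flow preserves $|z|$, and it fixes $z$ when $|z|\le3b$. It acts on $(p,q)$ by
$$(p,q)\mapsto\big(p/f'_{\tau\kappa}(q),\ f_{\tau\kappa}(q)\big).$$
Thus the image $X_1$ of $X$ lies in $\{|p|\le h/4\}$, and
$$\operatorname{dist}(z,\Gamma)>r\quad\text{at every point of }X_1\text{ with }|q|\le3a.\tag{2}$$

**Step 2: lift the inner part.** Let $\kappa_1(z)$ equal $1$ for $|z|\le R-r$ and $0$ for $|z|\ge R+r$. Apply the time-one map of $h\lambda(q)\kappa_1(z)$. This is the lifting move of symplectic folding [LM].

By (2), the points of $X_1$ with $|q|\le3a$ and $|z|<R$ move by $p\mapsto p-h\lambda'(q)$, with $q$ and $z$ unchanged. All other points of $X_1$ are fixed. The image $X_2$ lies in $\{|p|\le\eta\}$ and still satisfies (2). Its points with $|q|\le2a$ are of two kinds:

* *outer points*, with $|z|>R$ and $|p|\le h/4$;
* *inner points*, with $|z|<R$ and $3h/4\le p\le5h/4$.

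**Step 3: shear the inner part away.** By (2), the $p_2$-coordinates of the inner points lie in a compact set
$$E\subset(-2b,2b)\setminus\{t_1,\dots,t_J\}.$$
The components of the set on the right have length at most $2\ell$. So there is a smooth sawtooth function $S_0(p_2)$ with $S_0'=4b$ near $E$ and $|S_0|\le4b\ell$.

Let $S(z)$ be $S_0(p_2)$ times a cutoff that equals $1$ on $|z|\le7b$ and is supported in $|z|<8b$. Let $\sigma(p)$ be supported in $(h/4,2h)$ and equal to $1$ near $[h/2,3h/2]$. Apply the time-one map of
$$\sigma(p)\mu(q)S(z).$$
Outer points and points with $|q|>2a$ are fixed, and they lie outside $O(B)$.

Along the trajectory of an inner point, $q$ is constant and $z$ is translated in the $q_2$-direction with speed $4b\mu(q)$. By (1), $|\dot p|\le h/4$. The trajectory therefore stays in $\{h/2\le p\le3h/2,\ |z|\le6b\}$, where the cutoffs equal $1$. If $|q|<a$, it ends with $|z|\ge4b-R>b$. So no point of the final image lies in $O(B)$.

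Let $\psi_\beta$ be the composition of the three maps. ∎

### 3.2. Regular levels have soluble neighbourhoods

**Proposition 3.2.** For every $\varepsilon>0$, every compact set $K\subset Y$ has an $\varepsilon$-soluble compact neighbourhood in $M$.

*Proof.* Let $K^+$ be a compact neighbourhood of $K$ in $Y$.

**Disjoint holes that catch every orbit.** We claim that there are finitely many pairwise disjoint boxes, of arbitrarily small diameter, such that every forward $X_H$-orbit starting in $K^+$ enters one of their holes.

By compactness, there are finitely many cylinders $\{p=0,\ q\in I,\ z\in\Delta\}$, each in a chart as above, such that every such orbit runs through one of the cylinders from end to end. Here $I$ is a compact interval of positive length and $\Delta$ is a closed ball.

We treat the cylinders one at a time, choosing disjoint closed discs in $Y$ transverse to the flow. Each segment $I\times\{z_0\}$ of the current cylinder meets the previously chosen discs in a finite set. So there are an open interval $I(z_0)\subset I$ and an arbitrarily small $b(z_0)>0$ such that
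$$\{p=0,\ q\in I(z_0),\ |z-z_0|\le8b(z_0)\}$$
lies in the chart and misses those discs. Choose finitely many points $z_0$ such that the balls $|z-z_0|<b(z_0)$ cover $\Delta$. Choose pairwise distinct values $q(z_0)\in I(z_0)$, and add the discs
$$\{p=0,\ q=q(z_0),\ |z-z_0|\le8b(z_0)\}.$$
When all cylinders have been treated, thicken the discs to boxes with $a$ small. This proves the claim.

Let $\mathcal B$ be the set of those boxes that meet $K$. We take the diameters so small that $B\cap Y\subset K^+$ for each $B\in\mathcal B$.

**The rest is displaceable with arbitrarily small energy** (compare [LS]). Let $K'$ be $K^+$ with all the holes removed. It is compact and contains no complete forward orbit. Let $u\ge0$ be a smooth function on $M$ vanishing exactly on $K'$. By compactness, there is $T$ such that $\int_0^Tu\circ\phi_H^t\,dt>0$ on $K'$. Put
$$F=\int_0^T(T-t)\,u\circ\phi^t_H\,dt .$$
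Integration by parts gives
$$\{F,H\}=-Tu+\int_0^Tu\circ\phi_H^t\,dt>0\quad\text{on }K'.$$
Hence $\phi_F^\tau(K')\subset\{H<c\}$ for all small $\tau>0$, and so $e(K')=0$. Fix an open set $W\supset K'$ with $e(W)<\varepsilon$.

**Conclusion.** For $B\in\mathcal B$ we have $(B\cap Y)\setminus O(B)\subset K'$. So we can choose $\eta$ such that
$$\big(B\cap\{|p|\le\eta\}\big)\setminus O(B)\subset W\qquad\text{for all }B\in\mathcal B.$$
Let $s>0$ be given by Lemma 3.1 for all these boxes. Choose a compact neighbourhood $X$ of $K$ with
$$X\subset\{|H-c|\le s\}\cap\Big(W\cup\bigcup_{B\in\mathcal B}O(B)\Big).$$

Given $\delta$, apply Lemma 3.1 with $\delta/|\mathcal B|$ in each $B\in\mathcal B$, and let $g$ be the product of the resulting partitions. Then $V(g)\le\delta$. For a member $g_\beta$, let $\psi$ be the composition of the corresponding diffeomorphisms, which have disjoint supports.

Points of $X\cap\operatorname{supp}g_\beta$ that lie in a box of $\mathcal B$ are sent into $W$ by $\psi$. The other points already lie in $W$ and are fixed. Hence $e(X\cap\operatorname{supp}g_\beta)\le e(W)<\varepsilon$. ∎

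### 3.3. Isolating the critical points

**Lemma 3.3.** For every $\varepsilon>0$ there are $H\in C^\infty(M)$ and finitely many smooth functions $\rho_i:M\to[0,1]$ with disjoint supports such that:

* $\{H,\rho_i\}=0$ and $e(\operatorname{supp}\rho_i)<\varepsilon$ for all $i$;
* $\sum\rho_i=1$ near every critical point of $H$.

*Proof.* **Local models.** Write $z_j=(x_j,y_j)$ for the symplectic coordinate planes of $\mathbb R^{2n}$. Up to a linear change of coordinates and an overall sign, every nondegenerate quadratic form is one of
$$Q=\sum_j\pm|z_j|^2\qquad\text{or}\qquad Q=y_1^2-x_1^2+|z_2|^2+\sum_{j\ge3}\pm|z_j|^2 .$$
Indeed, if the index is odd, then either the index or the coindex is at least $3$, because $2n\ge4$.

For each such $Q$ we construct smooth functions $G$ and $J\ge0$, and a diffeomorphism $\Psi$ of $\mathbb R^{2n}$ fixing $0$, with these properties:

* $G$ and $J$ Poisson commute and are even in $y_1$;
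* $J$ is proper, and $P=J^{-1}(0)$ contains $0$;
* $Q\circ\Psi=G$ near $P$.

In the first case take $G=Q$, $J=\sum|z_j|^2$ and $\Psi=\mathrm{id}$.

In the second case put $h=y_1^2-x_1^2+x_1^4$ and
$$G=h+|z_2|^2+\sum_{j\ge3}\pm|z_j|^2,\qquad J=h^2+\sum_{j\ge2}|z_j|^2 .$$
Then $P$ is a figure eight in the $z_1$-plane. Let $G_t=G+2tx_1^2x_2$ for $t\in[0,1]$. The substitution $x_2\mapsto x_2+x_1^2$ turns $Q$ into $G_1$.

With $\lambda=1-2x_1^2-2tx_2$, we have $\partial_{x_1}G_t=-2x_1\lambda$ and $\partial_{y_1}G_t=2y_1$. On $P$, the equation $y_1=0$ forces $x_1\in\{0,\pm1\}$, and then $\lambda=\pm1$. So the vector field
$$\xi_t=x_2\,\frac{x_1\lambda\,\partial_{x_1}-x_1^2y_1\,\partial_{y_1}}{\lambda^2+y_1^2}$$
is smooth near $P$ and vanishes on $P$. It satisfies
$$dG_t(\xi_t)=-2x_1^2x_2=-\partial_tG_t .$$
Cut $\xi_t$ off away from $P$. Its time-one map fixes $P$ and pulls $G_1$ back to $G$ near $P$. Composing it with the substitution gives $\Psi$.

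**Inserting the models.** Take a Morse function $H_0$ on $M$. Choose disjoint connected open neighbourhoods of its critical points, each with displacement energy less than $\varepsilon$. Let $W$ be the neighbourhood of a critical point $o$. Take the model of the corresponding index, and let $\Delta\subset\mathbb R^{2n}$ be a closed ball centred at $0$ with $P$ in its interior.

Compose $\Psi$, a small dilation and a Morse chart. This gives an embedding $\iota:\Delta\to W$ with $\iota(0)=o$ and
$$H_0\circ\iota=H_0(o)+\alpha G\quad\text{near }P,$$
for some $\alpha\ne0$. Precomposing with $y_1\mapsto-y_1$ if necessary, we may assume that $\iota$ preserves orientation.

A small dilation followed by a Darboux chart gives a second embedding $\iota':\Delta\to W$, which pulls $\omega$ back to a positive multiple of the standard form. By the disc theorem [Pal], two orientation-preserving embeddings of a closed ball in a connected oriented manifold differ by a compactly supported diffeomorphism. So $\Phi\circ\iota'=\iota$ for some diffeomorphism $\Phi$ compactly supported in $W$.

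Replace $H_0$ by $H_0\circ\Phi$. Its only critical point in $W$ is $\iota'(0)$, and in the chart $\iota'$ it equals $H_0(o)+\alpha G$ near $P$. In this chart put $\rho=\theta\circ J$, where $\theta:\mathbb R\to[0,1]$ equals $1$ near $0$ and has sufficiently small support. Extend $\rho$ by zero. Doing this at every critical point proves the lemma. ∎

### 3.4. End of the proof

Take $H$ and $\rho_i$ from Lemma 3.3. Put $\rho=\sum\rho_i$ and $Z=\operatorname{supp}(1-\rho)$. The compact set $Z$ contains no critical point of $H$.

By Proposition 3.2, every $c\in\mathbb R$ lies in an open interval $I_c$ such that $Z\cap H^{-1}(I_c)$ is contained in an $\varepsilon$-soluble set. Choose a finite partition of unity $(\theta_\alpha)$ near $H(M)\subset\mathbb R$ subordinate to these intervals. The functions
$$\rho_i,\qquad(1-\rho)\,\theta_\alpha(H)$$
form a partition of unity $\chi$ on $M$. They Poisson commute, so $\nu(\chi)=0$. All their supports are $\varepsilon$-soluble; for $\rho_i$ the trivial partition $g=(1)$ shows this.

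For every $\delta>0$, Lemma 2.1 now gives a partition of unity $f$ whose supports have displacement energy less than $\varepsilon$, with
$$\nu(f)\le2\delta V(\chi)+\delta^2 .$$
Since $\chi$ does not depend on $\delta$, we can make this less than $\varepsilon$. Theorem A follows. ∎

## 4. Proof of Theorem B

### 4.1. Colouring a partition of unity

The next lemma plays the role of the coloured Freudenthal–Kuhn partition in [D]. The number of colours depends only on the multiplicity, and the Poisson bracket bound loses no factor.

**Lemma 4.1.** Let $f=(f_1,\dots,f_N)$ be a partition of unity with at most $m$ members positive at each point, and let $0<\gamma<1/2$. There are smooth functions $0=P_0\le P_1\le\dots\le P_{2m}$ such that:

1. $P_{2m}\ge\gamma$;
2. $\|\{P_{j-1},P_j\}\|_\infty\le\nu(f)$ for each $j$;
3. for each $j$, the support of $P_j-P_{j-1}$ is covered by pairwise disjoint compact sets $K_{ij}\subset\operatorname{supp}f_i$, $1\le i\le N$.

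*Proof.* Put $r=(\frac12-\gamma)/(4m)$. Let $\theta$ be smooth and nondecreasing, equal to $0$ on $(-\infty,\frac1{4m}+r]$ and to $1$ on $[\frac1{4m}+2r,\infty)$. Put $s_0=0$ and $s_i=f_1+\dots+f_i$. For $t\in[0,1]$ define functions on $M$ by
$$w_i(t)=\theta(t-s_{i-1})\,\theta(s_i-t),$$
$$\Pi_t=\sum_i\int_0^tw_i(\tau)\,d\tau=\sum_i\int_{-\infty}^{t-s_{i-1}}\theta(\sigma)\theta(f_i-\sigma)\,d\sigma .$$
Set $P_j=\Pi_{j/(2m)}$.

(1) Each index with $f_i>0$ contributes at least $f_i-\frac1{2m}-4r$ to $\Pi_1$. There are at most $m$ such indices, so $\Pi_1\ge\frac12-4mr=\gamma$.

(2) Differentiating on $M$ gives
$$d\Pi_t=\sum_iB_i\,df_i-\sum_iw_i(t)\,ds_{i-1},\qquad B_i=\int_{-\infty}^{t-s_{i-1}}\theta(\sigma)\theta'(f_i-\sigma)\,d\sigma\in[0,1].$$
At each point at most one $w_i(t)$ is nonzero. So the coefficient of $df_l$, which is $B_l-\sum_{i>l}w_i(t)$, lies in $[-1,1]$. The bound follows pointwise from the definition of $\nu(f)$.

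(3) Let $\tau_j=(2j-1)/(4m)$ and
$$K_{ij}=\{s_{i-1}+r\le\tau_j\le s_i-r\}.$$
For fixed $j$ these compact sets are pairwise disjoint, and $f_i\ge2r$ on $K_{ij}$. If $P_j>P_{j-1}$ at a point, then $w_i(\tau)>0$ there for some $i$ and some $\tau$ with $|\tau-\tau_j|\le\frac1{4m}$. That point lies in $K_{ij}$. ∎

### 4.2. Displacing a disjoint union after stabilization

The hypotheses in the earlier degree bounds were needed to control Hamiltonians supported in a disjoint union. The following elementary lemma makes them unnecessary. For a related qualitative statement, proved with relative symplectic cohomology, see [MSV].

Let $T_A=(\mathbb R/A\mathbb Z)\times(\mathbb R/\mathbb Z)$, with coordinates $(p,q)$ and form $dp\wedge dq$.

**Lemma 4.2.** Let $K_1,\dots,K_N\subset M$ be pairwise disjoint compact sets with $e(K_i)<E$. For all large $A$, the set $\big(\bigcup K_i\big)\times\{p=0\}$ has displacement energy less than $2E$ in $M\times T_A$.

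*Proof.* Choose $E'$ with $\max e(K_i)<E'<E$. After adding functions of time and reparametrizing time, we may assume that $K_i$ is displaced by a Hamiltonian $G^i_t$ with $|G^i_t|\le E'/2$.

Let $I\subset\mathbb R/\mathbb Z$ be a proper closed arc, and let $I_0$ be a closed arc in its interior. Choose smooth functions on the circle as follows:

* $\mu$ has values in $[0,1]$, is supported in the interior of $I$, equals $1$ on $I_0$, and has $\int|\mu'|=2$;
* $\lambda$ satisfies $\lambda'=-1$ on $I$;
* $F$ satisfies $F'>\frac{E'}2|\mu'|$ outside $I_0$, and $\max F-\min F<E$.

Such an $F$ exists because $\int\frac{E'}2|\mu'|=E'<E$. Fix $R>4\max(|F'|+E'|\mu'|)$. Take $A$ so large that all values of $p$ occurring below lie in $(-A/2,A/2)$.

We first put the sets at different heights. Let $\kappa\in C^\infty(M)$ equal $iR$ near $K_i$. The time-one map of $\lambda(q)\kappa(x)$ sends $K_i\times\{p=0\}$ to
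$$L_i=K_i\times\{p=-iR\lambda'(q)\}.$$
By invariance of displacement energy, it suffices to displace $\bigcup L_i$. Over the arc $I$, the set $L_i$ has height $p=iR$.

Let $\sigma:\mathbb R\to[0,1]$ equal $1$ on $[-R/4,R/4]$ and be supported in $(-R/2,R/2)$. Apply the time-one map of
$$\mu(q)\sum_i\sigma(p-iR)\,G^i_t(x),$$
and then that of $F(q)$. The summands have disjoint supports, so the total Hofer length is less than $E'+E<2E$.

A point $(x,p,q)\in L_i$ is sent to a point $(x',p',q)$ with
$$|p'-p+F'(q)|\le\tfrac{E'}2|\mu'(q)| .\tag{3}$$
Moreover $x'=x$ if $q\notin I$, and $x'=\phi^1_{G^i}(x)$ if $q\in I_0$.

Suppose that this image point lies in $L_j$. If $q\notin I$, then $j=i$ because $x'=x$. If $q\in I$, then $j=i$ because $|p'-p|<R$. Hence $x'\in K_i$ and $p'=p$. The first condition forces $q\notin I_0$. But then (3) gives $p'<p$, a contradiction. ∎

### 4.3. The estimate

On every closed symplectic manifold, the spectral invariant $c$ of the fundamental class has the following properties, with the appropriate sign convention. See [Oh] for the first two and [U] for the last two.

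* **(S1)** $c(F)-c(G)\le\int_0^1\max(F_t-G_t)\,dt$.
* **(S2)** $c(F\#G)\le c(F)+c(G)$, where $(F\#G)_t=F_t+G_t\circ(\phi_F^t)^{-1}$.
* **(S3)** If $F\ge0$ is autonomous, then $c(F)\le e(\operatorname{supp}F)$.
* **(S4)** If $F$ is autonomous and has no nonconstant contractible periodic orbits, then $c(F)=\max F$.

For autonomous $F$ and $G$ we have $|G\circ\phi_F^{-t}-G|\le t\|\{F,G\}\|_\infty$. So (S1) and (S2) give the familiar inequality (compare [EPZ, P])
$$c(F+G)\le c(F)+c(G)+\tfrac12\|\{F,G\}\|_\infty .\tag{4}$$

Let $f$ be subordinate to $\mathcal U$, let $E>e(\mathcal U)$, and take the functions $P_j$ from Lemma 4.1. By Lemma 4.2, we can choose $A$ and a bump function $\chi(p)\ge0$, with maximum $1$ and supported near $p=0$, such that each function $\chi\cdot(P_j-P_{j-1})$ on $M\times T_A$ has support of displacement energy less than $2E$.

The function $\chi$ Poisson commutes with functions on $M$. Hence, for $t>0$,
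$$\big\|\{t\chi P_{j-1},\,t\chi(P_j-P_{j-1})\}\big\|_\infty\le t^2\nu(f).$$
The nonconstant periodic orbits of any multiple of $\chi$ wind around the $q$-circle, so they are not contractible. Apply (S4) and (S1), and then (4) and (S3) $2m$ times:
$$\gamma t=c(\gamma t\chi)\le c(t\chi P_{2m})\le4mE+m\,t^2\nu(f).$$
This holds for all $t>0$, so $\gamma^2\le16m^2E\,\nu(f)$. Let $\gamma\to1/2$ and $E\to e(\mathcal U)$, and take the infimum over $f$. Theorem B follows. ∎

## 5. Proof of Theorem C

Let $D=[0,1]^2$ and $D'=(-10,10)^2$. A *grid of mesh* $\ell\le1$ is a translate of $(\ell\mathbb Z\times\mathbb R)\cup(\mathbb R\times\ell\mathbb Z)$.

**Lemma 5.1.** Let $X\subset D^n$ be compact and disjoint from a product $\Gamma_1\times\dots\times\Gamma_n$ of grids of mesh $\ell$. Then $X$ is displaced by a Hamiltonian that is compactly supported in $(D')^n$ and has Hofer length at most $15n\ell^2$.

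*Proof.* By compactness, there are compact sets $E_j\subset D\setminus\Gamma_j$ such that each $z\in X$ has $z_j\in E_j$ for some $j$.

Fix $j$. Cover $E_j$ by disjoint smooth closed discs of a common area $\alpha<\ell^2$, one in each grid cell that meets $D$. Pair each disc with its translate by $(5,0)$, which lies outside $D$.

These cells form an array with at most $\ell^{-1}+2$ rows and columns. So $D'$ contains disjoint open round discs of radius $3\ell$, one for each pair. In each of them, place two round discs of area $\alpha$, centred at distance $\ell$ from its centre on opposite sides. In the centred coordinate $\zeta$, take the Hamiltonian $\frac\pi2|\zeta|^2$, cut off between the radii $2\ell$ and $3\ell$. It takes values in $[0,15\ell^2]$, and its time-one map exchanges the two small discs.

By the disc theorem and Moser's argument, two ordered families of disjoint closed discs in $D'$ with the same areas are related by a compactly supported area-preserving diffeomorphism. Pulling back the sum of the model Hamiltonians gives a compactly supported function $G_j:D'\to[0,15\ell^2]$ with $\phi^1_{G_j}(E_j)\cap D=\emptyset$.

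The function $\sum_jG_j(z_j)$ generates the product flow, whose time-one map sends $X$ outside $D^n$. Cut it off away from the trajectories of $X$. ∎

We use the following functions in both parts. Given $k$ and $\ell$, choose $\ell$-periodic functions $\varphi_i:\mathbb R\to[0,1]$, $i\in\mathbb Z/k$, with disjoint supports, such that $\varphi_i=1$ near $\ell(i/k+\mathbb Z)$ and $|\varphi_i'|\le3k/\ell$. Put
$$b_i(p,q)=1-(1-\varphi_i(p))(1-\varphi_i(q)).$$
Then $b_i=1$ near a grid of mesh $\ell$, and $|db_i|\le6k/\ell$. At each point of $\mathbb R^2$, at most two of the $b_i$ are nonzero.

**Proof of part 1.** Multiplying $\omega$ by a constant changes only $C_M$. So we may assume that there are Darboux charts $(D')^n\to M$, say $L$ of them, and a partition of unity $(\chi_a)$ supported in the corresponding copies of $D^n$.

For $k\ge4$ and $\beta\in(\mathbb Z/k)^n$, define in each chart
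$$u_\beta=1-\prod_jb_{\beta_j}(z_j).$$
At each point at most $2^n\le k^n/2$ of these functions differ from $1$. So $V(u)=O(k/\ell)$ near $D^n$, and Lemma 2.2 gives partitions of unity with $V(g)=O(k^{1-n}/\ell)$.

Take $\ell=k^{1-n}$. By Lemma 2.1, the $Lk^n$ functions $\chi_ag_\beta$ form a partition of unity whose $\nu$ is bounded independently of $k$. Each support misses a product of grids. By Lemma 5.1 it has displacement energy at most $15n\,k^{2-2n}$. Now take $k=\lfloor(N/L)^{1/n}\rfloor$. ∎

**Proof of part 2.** Choose $r\ge1$ such that $L=5^{r+1}$ satisfies $L\le m<5L$. Put $n=5^r$ and $M=\mathbb R^{2n}/20\mathbb Z^{2n}$, with the flat metric. Take $k=5$, and let $1/\ell$ be a large integer. Below, $C_1$ denotes an absolute constant.

Index the $n$ coordinate planes by $j\in\mathbb F_5^r$. Let $\beta$ range over the $L$ affine maps $\mathbb F_5^r\to\mathbb F_5$, and put
$$A_\beta=\frac1n\sum_jb_{\beta(j)}(z_j).$$
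The planes are orthogonal, so $|dA_\beta|\le30/(\ell\sqrt n)$.

Two distinct affine maps agree at no more than $n/5$ points. So three distinct affine maps take three distinct values at all but at most $3n/5$ points. It follows that the sum of any three of the $A_\beta$ is at most $2+3/5$. Hence at each point at most two of the $A_\beta$ exceed $0.9$.

Fix a smooth function $\vartheta:\mathbb R\to[0,1]$ that equals $1$ on $(-\infty,0.9]$ and $0$ on $[0.95,\infty)$. Put $v_\beta=\vartheta(A_\beta)$. Then $v_\beta$ vanishes near a product of grids of mesh $\ell$. At each point at most two of the $v_\beta$ differ from $1$, so
$$V(v)\le\frac{C_1}{\ell\sqrt n}.$$

Next choose $L$ smooth functions $\zeta_\beta:\mathbb R/\mathbb Z\to[0,1]$ with disjoint supports, each equal to $1$ near some point. Put
$$\chi_\beta=\prod_j(1-\zeta_\beta(p_j))(1-\zeta_\beta(q_j)).$$
At each point at most $2n$ of the $\chi_\beta$ differ from $1$. The support of $\chi_\beta$ is a finite disjoint union of compact pieces, each contained in a unit cube. The functions $\chi_\beta$ do not depend on $\ell$, so for small $\ell$ we have $V(\chi)\le C_1/(\ell\sqrt n)$.

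Since $2n+2\le L/2$, Lemma 2.2 applies to $u_\beta=\chi_\beta v_\beta$. It gives a partition of unity with
$$V(g)\le\frac{8C_1}{L\ell\sqrt n}.$$
Split each $g_\beta$ into its pieces in the unit cubes. This does not change $V$, and the supports of the resulting partition have multiplicity at most $L\le m$. By Lemma 5.1, each support has displacement energy less than $16n\ell^2$. The associated cover satisfies
$$pb(\mathcal U)\,e(\mathcal U)\le\frac{64C_1^2}{L^2\ell^2n}\cdot16n\ell^2=\frac{1024\,C_1^2}{L^2}\le\frac C{m^2}.\qquad∎$$
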